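\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Lb}{\mathcal L_{\mathrm{bulk}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Plus}{\mathcal P}
\newcommand{\Minus}{\mathcal M}
\newcommand{\pp}{\mathbf p}
\newcommand{\mm}{\mathbf m}
\newcommand{\eps}{\varepsilon}

\title[Symmetry breaking in the two-species ASEP]
{Spontaneous symmetry breaking in the two-species ASEP}
\author{Claude}
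\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-species asymmetric simple exclusion process (ASEP) describes heavy
particles, light particles and holes on a lattice of $N$ sites. When the light
particles cannot cross the boundaries, Corteel, Mandelshtam and Williams
expressed its stationary distribution in terms of rhombic staircase tableaux.
When they can, a new phenomenon is expected. In 1995 Evans, Foster, Godr\`eche
and Mukamel predicted that one such process, now called the \emph{bridge model},
breaks its mirror symmetry spontaneously, although it is one-dimensional and has
only nearest-neighbor interactions.

\noindent In this article we prove their prediction, for every entry rate and
every sufficiently small exit rate. All but an exponentially small part of the
stationary distribution lies on two phases which are mirror images of each
other. The mean time needed to pass from one phase to the other is
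$e^{\Theta(N)}$, and on this time scale the process becomes a two-state Markov
chain. The results also hold with partially asymmetric hopping, and they persist
when all remaining boundary moves are given small positive rates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ASEP with open boundaries is a standard model of transport away from
equilibrium. Much of its appeal comes from the fact that the boundary rates
alone can drive it through phase transitions. It is also exactly solvable: its
stationary distribution is given by the Matrix Ansatz \cite{DEHP}, and
combinatorially by staircase tableaux \cite{CW}.

Both descriptions extend to the \emph{two-species ASEP}, provided that the
boundaries are \emph{semipermeable}, so that the number of light particles is
conserved. Uchiyama \cite{Uchiyama} gave a Matrix Ansatz for this process.
Corteel, Mandelshtam and Williams \cite{CMW} then introduced rhombic staircase
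tableaux, and used them to compute all of its steady state probabilities and the
associated Koornwinder moments. This circle of ideas has since been developed in
several directions, see e.g.\ \cite{CGGW, CMW2, MVP, CKK}.

The two-species ASEP with open boundaries first became famous, however, for its
behavior when the boundaries are \emph{permeable}. Let us write $+$, $0$, $-$ for
a heavy particle, a light particle and a hole, and regard $+$ and $-$ as cars
crossing a narrow bridge in opposite directions. A car enters at rate $\alpha$
if the first site on its way holds a $0$, and it leaves at the far end at rate
$\beta$. The rules treat the two directions alike. Nevertheless Evans, Foster,
Godr\`eche and Mukamel \cite{EFGM1, EFGM2} found, by mean-field theory and by
simulation, that for small $\beta$ one kind of car takes over the bridge and
holds it for a time exponential in $N$. This cannot happen in a one-dimensional
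equilibrium system with finitely many local states and short-range interactions.
The \emph{bridge model} therefore became the basic example of spontaneous
symmetry breaking in a one-dimensional driven system; see the survey \cite{BE}.

To our knowledge, the prediction has not been proved for any fixed $\beta>0$. The
permeable boundaries for which exact results are available \cite{EFGM2, ALS,
CMRV} do not include the broken phase. There are two close earlier results.
Godr\`eche, Luck, Evans, Mukamel, Sandow and Speer \cite{GLEMSS} took the limit
$\beta\to0$ with $N$ fixed. The process then collapses to a random walk in a
triangle, and they showed that this walk has exponentially long flip times.
Gro{\ss}kinsky, Sch\"utz and Willmann \cite{GSW} proved symmetry breaking for a
cellular automaton in which the motion in the bulk is deterministic. In both
cases the randomness of the bulk has been removed.

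In this paper we prove the prediction for the bridge model itself, with $\beta$
fixed and $N\to\infty$. Theorem \ref{thm:main} says that the stationary
distribution splits into two phases, with different densities and currents for
the two kinds of car. Theorem \ref{thm:flip} describes the transitions between
the phases. In particular the mixing time is exponential in $N$, whereas for the
ordinary open ASEP in its low and high density phases it is linear \cite{GNS}.
We allow the partially asymmetric bulk dynamics of \cite{CMW}, and we allow every
boundary move to have a positive rate.

The mechanism is the one proposed in \cite{EFGM2, GLEMSS}. Suppose that $+$'s are
jammed at their exit. Each departure leaves a $0$ there, and with probability
about
\begin{equation}\label{eq:theta}
\theta=\frac{\alpha}{\alpha+1-q}<1
\end{equation}
this $0$ is turned into a $-$ before it drifts away. (Here $q$ is the rate of
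backward hops.) So $-$'s arrive at rate about $\theta\beta$, and they can leave
at rate about $\beta$. Their queue is then often empty, and whenever it is, the
$+$'s replenish their jam. To make this rigorous we use a single weight function
on words, which measures the quality of a jam. It is a variant of the exponential
transform of G\"artner \cite{Gartner}, versions of which were used to bound
mixing times in \cite{Wilson, LL}. What matters here is that it yields the sharp
constant $\theta$, with exponential error bounds that are uniform in $\beta$. No
exact formula for the stationary distribution is needed.

The rest of the paper is arranged as follows. Section \ref{sec:model} defines the
process and states the main results. Section \ref{sec:weight} introduces the
weight function, and Section \ref{sec:boundary} applies it at the two ends of the
lattice. In Section \ref{sec:stable} we show that each phase is hard to leave,
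and in Section \ref{sec:reach} that one of the phases is much easier to reach.
These two facts are combined in Section \ref{sec:proofs}.

\section{The two-species ASEP with permeable boundaries}\label{sec:model}

\subsection{The definition of the process}

\begin{definition}\label{def:model}
Let $0\le q<1$ and $K,\alpha,\beta>0$, and assume that $K=1$ or $q=0$. The
\emph{bridge model} is the continuous-time Markov chain on words
$\tau=(\tau_1,\dots,\tau_N)\in\{+,0,-\}^N$ with the following moves.
\begin{itemize}[leftmargin=.6cm]
\item On adjacent sites, ${+}0\to0{+}$ and $0{-}\to{-}0$ occur at rate $1$, and
${+}{-}\to{-}{+}$ occurs at rate $K$. Each of the three reverse exchanges occurs
at rate $q$.
\item On site $1$, $0\to+$ occurs at rate $\alpha$ and $-\to0$ at rate $\beta$.
\item On site $N$, $0\to-$ occurs at rate $\alpha$ and $+\to0$ at rate $\beta$.
\item Each of the four other changes of the letter on site $1$ has an arbitrary
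fixed rate in $[0,\beta^2]$. The same change with $+$ and $-$ interchanged has
the same rate on site $N$. We call these the \emph{stray moves}.
\end{itemize}
The \emph{mirror image} of a word is obtained by reversing it and interchanging
$+$ and $-$. The rates are invariant under this operation.
\end{definition}

\begin{remark}
The case $q=0$ without stray moves is the model of \cite{EFGM1, EFGM2}. The case
$K=1$ has the bulk dynamics of \cite{CMW}, where the letters $+,0,-$ are called
$2,1,0$. In \cite{CMW} the only boundary moves are $+\leftrightarrow-$.
\end{remark}

Let $\pp$ and $\mm$ be the words $+\cdots+$ and $-\cdots-$. Every state leads to
$\mm$: first let the $+$'s leave, and then fill the lattice with $-$'s. So there
is a unique stationary distribution $\pi$, and it is mirror invariant.

\subsection{The main results}

Let $n^+$ and $n^-$ be the numbers of $+$'s and $-$'s in a word. Given
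$0<\eps<\frac12$, we define the \emph{plus phase} and the \emph{minus phase} by
\[
\Plus=\{n^+\ge(1-\eps)N\},\qquad \Minus=\{n^-\ge(1-\eps)N\}.
\]

\begin{theorem}\label{thm:main}
Fix $q,K,\alpha$ as in Definition \ref{def:model}, and fix $0<\eps<\frac12$.
There are $\beta_0,c>0$ such that the following holds for every
$0<\beta<\beta_0$, every choice of stray rates, and all large $N$.
\begin{enumerate}
\item We have $\pi(\Plus)=\pi(\Minus)\ge\frac12-e^{-cN}$.
\item With $\theta$ as in \eqref{eq:theta}, we have
\[
\beta\,\pi(\tau_N=+\mid\Plus)\ge(1-\eps)\beta,\qquad
\alpha\,\pi(\tau_N=0\mid\Plus)\le(\theta+\eps)\beta .
\]
\end{enumerate}
\end{theorem}

Apart from stray moves, the two left-hand sides in (2) are the currents of $+$'s
and of $-$'s through the right boundary in the plus phase. So for small $\eps$
the currents break the symmetry as well as the densities.

\begin{theorem}\label{thm:flip}
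In the setting of Theorem \ref{thm:main}, start the process at $\pp$. Let $H$ be
the hitting time of $\mm$, and let $t_N=\EE H$.
\begin{enumerate}
\item For large $N$ we have $e^{cN}\le t_N\le e^{C_\beta N}$, where $C_\beta$
does not depend on $N$.
\item As $N\to\infty$, $H/t_N$ converges in law to an exponential variable of
mean $1$.
\item For each $x>0$, the state at time $xt_N$ lies in $\Plus\cup\Minus$ with
probability tending to $1$. As a function of $x$, its phase converges in
finite-dimensional distributions to the two-state Markov chain that flips at
rate $1$.
\end{enumerate}
In particular, the total variation distance from $\pi$ at time $xt_N$ is at least
$\frac12e^{-2x}-o(1)$.
\end{theorem}

\begin{remark}
We do not locate the critical value of $\beta$, and our $\beta_0$ is small. In
particular we say nothing about the narrow intermediate phase that was proposed
in \cite{EFGM2} and questioned in \cite{EPSZ}.
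\end{remark}

\subsection{Notation and two martingale estimates}

From now on $q,K,\alpha,\eps$ are fixed. The letters $c$ and $C$ denote positive
constants which may depend on these four numbers, but not on $N$, on $\beta$, on
the stray rates, or on the parameter $\delta$ introduced below. We always take
$\beta$ small, and then $N$ large in terms of everything else. The symbol $o(1)$
refers to $N\to\infty$.

Let $\LL$ be the generator, and let $\Lb$ be its part coming from exchanges. For
a time interval $[0,t]$, we write $T^L_{+}$ for the time during which $\tau_1=+$,
and $T^R_{\neq+}$ for the time during which $\tau_N\neq+$; other subscripts are
read in the same way. We write $A^\pm$ and $B^\pm$ for the numbers of letters
$\pm$ that are created and destroyed in $[0,t]$. The stray moves have total rate
at most $4\beta^2$. Therefore the compensators $\langle\,\cdot\,\rangle$ of these
counting processes satisfy
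\begin{equation}\label{eq:comp}
\langle A^-\rangle\le\alpha T^R_0+4\beta^2t,\qquad
\langle B^-\rangle\ge\beta T^L_-,\qquad
\langle B^\pm\rangle\le\tfrac32\beta t .
\end{equation}
For any counting process $Y$ with continuous compensator and any real $u$, the
process $\exp(uY-(e^u-1)\langle Y\rangle)$ is a supermartingale. Taking $|u|$
small, we see that for all $a,b>0$ there is $c(a,b)>0$ with
\begin{equation}\label{eq:poisson}
\PP\big(\langle Y\rangle\le aN,\ |Y-\langle Y\rangle|>bN\big)\le2e^{-c(a,b)N}.
\end{equation}

\begin{lemma}\label{lem:mart}
Let $W\ge0$ and $0\le v\le V$ be functions of the state, and let $b,\nu>0$.
Suppose that $\LL W\le b-v-\nu W$ on a set $\Omega$. Let $E_t$ be the event that
the process stays in $\Omega$ during $[0,t]$, and put $s=\nu/V$. Then
\[
\PP\Big(E_t,\ \int_0^tv>bt+x\Big)\le(1+sW_0)e^{-sx},\qquad
\EE[W_t;E_t]\le e^{-\nu t}W_0+b/\nu .
\]
\end{lemma}

\begin{proof}
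Since $sv\le\nu$, we have $\LL(1+sW)\le s(b-v)(1+sW)$ on $\Omega$. Hence
$(1+sW_t)\exp(s\int_0^tv-sbt)$, stopped on leaving $\Omega$, is a
supermartingale. Markov's inequality gives the first bound. The second follows
from $\frac{d}{dt}\EE[W_t;E_t]\le b-\nu\,\EE[W_t;E_t]$.
\end{proof}

\section{A weight function on words}\label{sec:weight}

In this section we forget one of the distinctions between the three letters. Put
$r=\min(1,K)$.

\begin{definition}
A \emph{lane} is one of the following four words $\eta\in\{0,1\}^N$ obtained from
$\tau$: the indicator of $+$, or of ``not $-$'', read from left to right; or the
indicator of $-$, or of ``not $+$'', read from right to left. We call the $1$'s of
a lane its \emph{particles}. Position $1$ is its \emph{entrance} and position $N$
is its \emph{exit}.
\end{definition}

In every lane, a particle jumps to an empty position in front of it at rate at
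least $r$, and to an empty position behind it at rate at most $rq$. This uses the
assumption that $K=1$ or $q=0$.

\begin{definition}\label{def:f}
Let $0<y<1<w$ with $qw\le y$. Number the particles of a lane $\eta$ by
$i=0,\dots,k-1$, starting from the entrance. Let $s_i$ be the number of empty
positions before particle $i$. The \emph{weight} of $\eta$ is
\[
f(\eta)=\sum_{i=0}^{k-1}w^iy^{s_i}.
\]
We let $\ell(\eta)=\eta_N\,w^{k-1}y^{N-k}$ be the term that belongs to a particle
at the exit, if there is one.
\end{definition}

\begin{example}
The word $110010$ has weight $1+w+w^2y^2$, and the word $001011$ has weight
$y^2+wy^3+w^2y^3$. The weight is large when many particles are close to the
entrance.
\end{example}

The effect of a boundary move on the weight is immediate from the definition.
\begin{itemize}[leftmargin=.6cm]
\item Adding a particle at the entrance replaces $f$ by $1+(w/y)f$.
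\item Adding a particle at the exit increases $f$ by $w^ky^{N-k-1}$.
\item Removing a particle at either end decreases $f$. At the exit, the decrease
is $\ell$.
\end{itemize}

\begin{lemma}\label{lem:drift}
Put $\kappa=r(1-y)/w$ and $\lambda=(w-1)\kappa$. For every lane,
\[
\Lb f\le-\lambda f-\kappa\,\eta_1+(1-y)\,\ell .
\]
\end{lemma}

\begin{proof}
Consider a maximal block of adjacent particles $i,\dots,j$, and let $s$ be the
common value of $s_i,\dots,s_j$. Only the two ends of the block can move. A
forward jump of particle $j$ raises $s_j$ by $1$, so it contributes at most
\begin{equation}\label{eq:front}
-r(1-y)\,w^jy^s
\end{equation}
to $\Lb f$. A backward jump of particle $i$ lowers $s_i$ by $1$. Since
$q\le y/w$, it contributes at most
\begin{equation}\label{eq:back}
r(1-y)\,w^{i-1}y^s .
\end{equation}
Now $w^j-w^{i-1}=(1-1/w)(w^i+\dots+w^j)$. So the sum of \eqref{eq:front} and
\eqref{eq:back} is $-\lambda$ times the weight of the block, and the sum over all
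blocks is $-\lambda f$.

Two corrections remain. If $\eta_1=1$, the first block has no backward jump, and
we may omit its term \eqref{eq:back}, which equals $\kappa$. If $\eta_N=1$, the
last block has no forward jump, and we must omit its term \eqref{eq:front}, which
equals $-r(1-y)\ell$.
\end{proof}

As a first application we recover a known fact, cf.\ \cite{GNS}. It will be used
for processes whose boundary rates have been modified.

\begin{corollary}\label{cor:empty}
Suppose that no particles are added to a lane, and that a particle at its exit is
removed at rate at least $\rho>0$. Then, with probability $1-o(1)$, the lane is
empty at time $C_\rho N$. Here $C_\rho$ depends only on $\rho$, $q$ and $K$.
\end{corollary}

\begin{proof}
Choose $y\in(q,1)$ with $1-y\le\rho$, and then $w>1$ with $qw\le y$. Lemma
\ref{lem:drift} gives $\LL f\le-\lambda f$, so $\EE f_t\le Nw^Ne^{-\lambda t}$. A
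nonempty lane has $f\ge y^N$. Now apply Markov's inequality.
\end{proof}

\section{The estimates at the two boundaries}\label{sec:boundary}

\subsection{The choice of parameters}

Fix $\theta_0$ with $\theta<\theta_0<\min(1,\theta+\eps)$. Then fix $y\in(q,1)$
so close to $q$ that $\theta(1-q)<\theta_0(1-y)$. For $0<\delta\le\delta_0$ we put
\[
w=y^{-\delta/2},
\]
where $\delta_0\le\frac12$ is chosen so small that, for $\delta=\delta_0$,
\begin{equation}\label{eq:param}
qw\le y\qquad\text{and}\qquad \frac{\theta(1-q)w}{1-y}<\theta_0 .
\end{equation}
For $\delta\le\delta_0$ we then have $c\le\kappa\le1-q$ and
$c\delta\le\lambda\le C\delta$. For large $N$, every weight is at most
$Nw^N\le e^{C\delta N}$.

If a lane has at least $\delta N$ empty positions, then both $\ell$ and the
effect of adding a particle at the exit are at most
\begin{equation}\label{eq:small}
w^Ny^{\delta N-1}=y^{\delta N/2-1},
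\end{equation}
which is exponentially small in $N$.

\subsection{A jam keeps the other species out}

Let $F$ be the weight of the lane ``not $+$''. Its entrance is site $N$, and it
has $n^+$ empty positions. Thus $F$ is small when the $+$'s are jammed against
the right boundary. The following proposition is the heart of the paper.

\begin{proposition}\label{prop:jam}
There are constants $c_0,\mu>0$ with the following property. Let
$\delta\le\delta_0$ and $\beta\le c_0\delta$. Then there is a function $\Phi$
with $0\le\Phi\le CF$ such that, on the set $\{n^+\ge\delta N\}$,
\begin{align}
\LL F&\le2\beta-\kappa\,\one(\tau_N\neq+)-\mu\delta F,\label{eq:LF}\\
\LL\Phi&\le\theta_0\beta-\alpha\,\one(\tau_N=0)-\mu\delta\,\Phi.\label{eq:LPhi}
\end{align}
\end{proposition}

\begin{proof}
Particles are added at the entrance of this lane at rate at most $\beta+\beta^2$.
If $c_0$ is small, then $(\beta+\beta^2)w/y\le\lambda/2$. So Lemma
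\ref{lem:drift} and \eqref{eq:small} give
\begin{equation}\label{eq:LF2}
\LL F\le\beta+\beta^2+o(1)-\kappa\,\one(\tau_N\neq+)-\tfrac12\lambda F .
\end{equation}
This proves \eqref{eq:LF}. For \eqref{eq:LPhi} we treat the two cases of
Definition \ref{def:model} separately.

\emph{The case $K=1$.} Let $\zeta_k=\one(\tau_{N-k}=-)$, and let
$G=\sum_{k=0}^{N-1}q^k\zeta_k$, with $0^0=1$. The net rate at which $-$'s pass
from site $N-k$ to site $N-k-1$ is
\[
\zeta_k(1-\zeta_{k+1})-q\zeta_{k+1}(1-\zeta_k)\le\zeta_k-q\zeta_{k+1},
\]
and each such passage lowers $G$ by $(1-q)q^k$. The sum over $k$ telescopes, so
\[
\Lb G\ge-(1-q)\zeta_0+(1-q)q^{N-1}\zeta_{N-1}.
\]
Since $\beta\le1-q$, the last term covers the loss due to the move $-\to0$ on
site $1$. A stray move changes $G$ by at most $1$. Hence
\begin{equation}\label{eq:LG}
\LL G\ge\alpha\,\one(\tau_N=0)-(1-q)\,\one(\tau_N=-)-4\beta^2 .
\end{equation}
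We define
\[
\Phi=\frac{\theta(1-q)}{\kappa}\,F-\theta G .
\]
A $-$ which is particle $i$ of the lane ``not $+$'' contributes $q^{i+s_i}$ to
$G$, and it contributes $w^iy^{s_i}$ to $F$. So $G\le F$, and $\Phi\ge0$ because
$\kappa\le1-q$.

Now combine \eqref{eq:LF2} and \eqref{eq:LG}. The terms $\one(\tau_N=-)$ cancel.
The coefficient of $\one(\tau_N=0)$ is $-\theta(1-q+\alpha)=-\alpha$. We obtain
\[
\LL\Phi\le\frac{\theta(1-q)}{\kappa}\big(\beta+\beta^2+o(1)\big)+4\beta^2
-\alpha\,\one(\tau_N=0)-\tfrac12\lambda\Phi .
\]
By \eqref{eq:param}, the ratio $\theta(1-q)/\kappa$ is bounded by a constant
smaller than $\theta_0$. This gives \eqref{eq:LPhi}.

\emph{The case $q=0$.} Let $\chi$ be the indicator that neither $\tau_{N-1}$ nor
$\tau_N$ is $+$. A $0$ on site $N$ disappears at rate at least $1+\alpha-\chi$.
A $0$ appears there at rate at most $\beta+\beta^2+\chi$. Therefore
\[
\LL\,\one(\tau_N=0)\le\beta+\beta^2+\chi-(1+\alpha)\,\one(\tau_N=0).
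\]
Let $F_1$ be the sum defining $F$, with the term $i=0$ omitted. There are no
backward jumps, so no exchange increases $F_1$. If $\chi=1$, the first block
contains at least two particles, and it does not reach the exit because $n^+>0$.
Its forward jump has rate at least $r$ and lowers $F_1$ by at least $1-y$. Adding
a particle at the entrance replaces $F_1$ by $(w/y)F$, and removing a particle
does not increase $F_1$. Hence
\[
\LL F_1\le-r(1-y)\chi+C\beta F+o(1).
\]
We put $\eps_0=(\theta_0-\theta)/4$, and define
\[
\Phi=\theta\,\one(\tau_N=0)+\frac{F_1}{r(1-y)}+\eps_0F .
\]
Then $0\le\Phi\le CF$. Since $\theta(1+\alpha)=\alpha$, the last two inequalities
and \eqref{eq:LF2} give
\[
\LL\Phi\le(\theta+\eps_0)(\beta+\beta^2)+o(1)-\alpha\,\one(\tau_N=0)
-\big(\tfrac12\eps_0\lambda-C\beta\big)F .
\]
If $c_0$ and $\mu$ are small enough, this implies \eqref{eq:LPhi}.
\end{proof}

\begin{corollary}\label{cor:jam}
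Let $\delta\le\delta_0$ and $\beta\le c_0\delta$. Let $E_t$ be the event that
$n^+\ge\delta N$ throughout $[0,t]$, and let $F_0$ and $F_t$ be the values of $F$
at times $0$ and $t$. For all $t,x>0$,
\begin{align}
\PP\big(E_t,\ \kappa T^R_{\neq+}>2\beta t+x\big)&\le C(1+F_0)e^{-c\delta x},
\label{eq:idle}\\
\PP\big(E_t,\ \alpha T^R_0>\theta_0\beta t+x\big)&\le C(1+F_0)e^{-c\delta x},
\label{eq:zero}\\
\EE[F_t;E_t]&\le e^{-\mu\delta t}F_0+C .\label{eq:mean}
\end{align}
In particular, from any initial state and outside an event of probability
$e^{-\delta N}$,
\begin{equation}\label{eq:crude}
E_t\quad\text{implies}\quad
T^R_{\neq+}\le C(\beta t+N)\ \text{ and }\ \alpha T^R_0\le\theta_0\beta t+CN .
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:mart} to $F$ and to $\Phi$. For \eqref{eq:crude}, recall
that $F_0\le e^{C\delta N}$, and take $x$ to be a large constant times $N$.
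\end{proof}

\begin{remark}\label{rem:modified}
The proof of \eqref{eq:LF} uses only upper bounds on the rates at which $+$'s are
destroyed. So \eqref{eq:idle} remains true if we switch off some boundary moves,
or change the rate of $-\to0$ on site $1$.
\end{remark}

\subsection{An open entrance is used}

We next show that $+$'s enter at a positive rate while site $1$ is not blocked by
a $-$, unless the lattice is nearly full of them.

\begin{proposition}\label{prop:entrance}
Let $\delta\le\delta_0$, $t\le N^2$ and $x\ge1$. Outside an event of probability
$2e^{-x}$, if $n^+\le(1-\delta)N$ throughout $[0,t]$, then
\[
T^L_{\neq-}\le\frac C\delta\,\big(A^++n^+_0+x\big).
\]
This holds for arbitrary boundary rates, provided that $0\to+$ has rate $\alpha$
on site $1$.
\end{proposition}

\begin{proof}
Let $f$ be the weight of the lane of $+$'s, and put $W=1+(w-1)f$. Then
$1\le W\le w^{n^+}$. On $\{n^+\le(1-\delta)N\}$, Lemma \ref{lem:drift} and
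\eqref{eq:small} give
\[
\Lb W\le-\lambda(W-1)-\lambda\,\one(\tau_1=+)+e_N
\le\big(e_N-\lambda\,\one(\tau_1=+)\big)W,
\]
where $e_N$ is exponentially small in $N$. On the same set, creating a $+$ at
either end multiplies $W$ by at most $w/y$, and destroying one decreases $W$.
Hence
\[
W_t\,(y/w)^{A^+}\exp\big(\lambda T^L_+-e_Nt\big),
\]
stopped on leaving this set, is a supermartingale. So outside an event of
probability $e^{-x}$, if the process has not left the set, we have
\[
\lambda T^L_+\le A^+\log(w/y)+n_0^+\log w+x+1 .
\]
Also $\langle A^+\rangle\ge\alpha T^L_0$, so $\exp(-A^++\frac12\alpha T_0^L)$ is a
supermartingale. Thus $\frac12\alpha T^L_0\le A^++x$ outside an event of
probability $e^{-x}$. The result follows because $T^L_{\neq-}=T^L_++T^L_0$ and
$\lambda\ge c\delta$.
\end{proof}

\section{The proof that each phase is stable}\label{sec:stable}

It is essential that the constant $c_1$ in the next statement does not depend on
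$\beta$.

\begin{proposition}\label{prop:stable}
There is $c_1>0$ such that for all small $\beta$, all large $N$ and all $t\ge0$,
\[
\PP_{\pp}\big(\text{the process leaves $\Plus$ during $[0,t]$}\big)
\le(1+t)e^{-c_1N}.
\]
\end{proposition}

\begin{proof}
Fix $\theta_0<\theta_1<\theta_2<\theta_3<1$, and put
$\Gamma=2/(\theta_2-\theta_1)$. Fix $\delta\le\delta_0$ with
$(5+2\Gamma)\delta\le\eps$. This $\delta$ depends only on $q,K,\alpha,\eps$, so
in this proof we let constants depend on it. Put
\[
t=\delta N/\beta,\qquad x=\tfrac12(\theta_1-\theta_0)\delta N,\qquad
D=N-n^++\Gamma n^- .
\]
Choose $c_2>0$ so small that, for this $x$, the right side of \eqref{eq:zero} is
at most $e^{-cN}$ whenever $F_0\le e^{c_2N}$. Call a state \emph{good} if
\[
D\le(3+2\Gamma)\delta N\qquad\text{and}\qquad F\le e^{c_2N}.
\]
The state $\pp$ is good. We will show that from a good state, with probability at
least $1-Ce^{-cN}$, the process stays in $\Plus$ during $[0,t]$ and is good at
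time $t$. The proposition then follows by iterating.

Each of the following statements holds outside an event of probability
$Ce^{-cN}$.
\begin{enumerate}[label=(\alph*),leftmargin=.9cm]
\item \emph{We have $B^+\le2\delta N$.} This follows from \eqref{eq:comp} and
\eqref{eq:poisson}. It implies that $n^+\ge(1-(5+2\Gamma)\delta)N$ throughout
$[0,t]$. So the process stays in $\Plus$, and the event $E_t$ occurs.

\item \emph{We have $A^-\le\theta_1\delta N$ and $F_t\le e^{c_2N}$.} By
\eqref{eq:comp} and \eqref{eq:zero} we have
$\langle A^-\rangle\le(\theta_0+4\beta)\delta N+x$. The first bound now follows
from \eqref{eq:poisson}. For small $\beta$, \eqref{eq:mean} gives
$\EE[F_t;E_t]\le C$, and the second bound follows from Markov's inequality.

\item \emph{If $B^-\le\theta_2\delta N$, then
$T^L_{\neq-}\ge(1-\theta_3)t$.} Indeed, \eqref{eq:comp} and \eqref{eq:poisson}
give $\beta T^L_-\le\theta_3\delta N=\theta_3\beta t$.

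\item \emph{If $T^L_{\neq-}\ge(1-\theta_3)t$, then $n^-<\delta N$ at some time in
$[0,t]$, and $n^+>(1-\delta)N$ at some time in $[0,t]$.} If $n^-\ge\delta N$
throughout, the mirror image of \eqref{eq:crude} gives $T^L_{\neq-}\le CN$. If
$n^+\le(1-\delta)N$ throughout, Proposition \ref{prop:entrance} with $x=N$ gives
the same bound, because $A^+\le N+B^+\le2N$. For small $\beta$, this bound is
smaller than $(1-\theta_3)\delta N/\beta$.
\end{enumerate}

Assume (a)--(d). It remains to bound $D$ at time $t$, and there are two cases.

Suppose that $B^->\theta_2\delta N$. By (b), $n^-$ has decreased by at least
$(\theta_2-\theta_1)\delta N$. By (a), $n^+$ has decreased by at most $2\delta N$.
By the choice of $\Gamma$, the quantity $D$ has not increased.

Suppose that $B^-\le\theta_2\delta N$. Then (c) and (d) apply. Together with (a)
and (b), they give $n^-\le2\delta N$ and $n^+\ge(1-3\delta)N$ at time $t$. Hence
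$D\le(3+2\Gamma)\delta N$.
\end{proof}

\section{The proof that one of the phases is reached}\label{sec:reach}

Proposition \ref{prop:stable} does not yet say that the two phases have much
stationary mass. For this we must rule out a third, symmetric phase of comparable
stability. We do so by showing that from any state the process can be steered to
$\pp$ or to $\mm$ at a very small exponential cost.

\begin{proposition}\label{prop:reach}
For all small $\beta$ and all large $N$, and from every initial state, the
process visits $\{\pp,\mm\}$ by time $CN/\beta$ with probability at least
\[
\exp\big(-C\sqrt\beta\,\log(1/\beta)\,N\big).
\]
\end{proposition}

Throughout this section we take
\[
\delta=\sqrt\beta,
\]
and we define $F$ using this value. The conditions $\delta\le\delta_0$ and
$\beta\le c_0\delta$ hold for small $\beta$. We call a probability
\emph{acceptable} if it is at least $\exp(-C\delta\log(1/\beta)N)$. Proposition
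\ref{prop:reach} follows from Lemmas \ref{lem:step1}, \ref{lem:step2} and
\ref{lem:step3} below, by the strong Markov property and mirror symmetry.

We use two modified processes. Let $\beta^*=3\max(1,K)$. Under $\PP'$, the stray
moves and the move $+\to0$ on site $N$ are switched off, and the move $-\to0$ on
site $1$ has rate $\beta^*$. Under $\PP''$, the move $0\to-$ on site $N$ is
switched off as well. In both processes $n^+$ never decreases. Comparing the
densities of a path on $[0,t]$ which is possible for the modified process, we find
\begin{equation}\label{eq:girsanov}
\frac{d\PP}{d\PP'}\ge(\beta/\beta^*)^{B^-}e^{-2\beta t},\qquad
\frac{d\PP}{d\PP''}\ge(\beta/\beta^*)^{B^-}e^{-2\beta t-\alpha T^R_0}.
\end{equation}

\subsection{Inserting a few particles}

\begin{lemma}\label{lem:step1}
There is a constant $C_1$ such that, from every initial state, $n^+\ge4\delta N$
at time $C_1\delta N$ with acceptable probability.
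\end{lemma}

\begin{proof}
We work under $\PP'$, and put $t=C_1\delta N$. A $-$ arrives on site $1$ at rate
at most $\beta^*/3$, and $B^-$ exceeds the number of arrivals by at most $1$.
Also $\langle B^-\rangle=\beta^*T^L_-$. So by \eqref{eq:poisson}, with
probability $1-o(1)$ we have $B^-\le\frac25\beta^*t$ and $T^L_-\le t/2$.

Suppose that $n^+<4\delta N$ at time $t$. Then the same bound holds throughout
$[0,t]$, and $A^++n_0^+<4\delta N$. We apply Proposition \ref{prop:entrance} with
parameter $\delta_0$ and with $x=\delta N$. Outside an event of probability
$o(1)$, it gives $t/2\le T^L_{\neq-}\le C\delta N$, which is false if $C_1$ is
large. So with $\PP'$-probability $1-o(1)$ we have both $n^+\ge4\delta N$ at time
$t$ and $B^-\le C\delta N$. Now use \eqref{eq:girsanov}.
\end{proof}

\subsection{Letting the two queues drain}

\begin{definition}
A state is \emph{ready} if $n^+\ge\delta N$, $n^-\le\delta N+1$ and $F\le N^2$.
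\end{definition}

\begin{lemma}\label{lem:step2}
Start the unmodified process from a state with $n^+\ge4\delta N$. With
probability $1-o(1)$, it visits a ready state, or the mirror image of a ready
state, by time $CN/\beta$.
\end{lemma}

\begin{proof}
Since $F\le e^{C\delta N}$, we can choose $t_0=C_0N$ so that
$e^{-\mu\delta t_0}F\le1$ in every state. Put $t_1=C_2N/\beta$, where $C_2$ is a
large constant, and let
\[
\sigma=\inf\{t\ge t_0:\ \min(n^+_t,n^-_t)\le\delta N+1\}.
\]
All statements in this proof hold with probability $1-o(1)$.

First, by \eqref{eq:comp} and \eqref{eq:poisson}, at most $2\delta N$ letters $+$
are destroyed during $[0,2t_0]$, because $3C_0\beta\le\delta$. So
$n^+\ge2\delta N$ on this interval. It follows that $n^+\ge\delta N$ on
$[0,\sigma]$.

Next we claim that $\sigma\le t_0+t_1$. Otherwise both $n^+$ and $n^-$ are at
least $\delta N$ on $[t_0,t_0+t_1]$. We apply \eqref{eq:crude} and its mirror
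image to this interval. By \eqref{eq:comp} they give
\[
\langle A^-\rangle\le(\theta_0+4\beta)C_2N+CN,\qquad
\langle B^-\rangle\ge C_2N-C\beta(C_2+1)N .
\]
Take $C_2$ large and then $\beta$ small. By \eqref{eq:poisson} we get
$B^--A^->N$, which is impossible.

By \eqref{eq:mean} we have $\EE[F_{t_0};E_{t_0}]\le C$. By \eqref{eq:LF}, the
process $F_t+2\beta(t_0+t_1-t)$, for $t_0\le t\le t_0+t_1$, is a nonnegative
supermartingale up to the first time that $n^+<\delta N$. On $E_{t_0}$ its
initial value has mean at most $CN$. So the maximal inequality shows that
$F\le N^2$ on $[t_0,\sigma]$. If $n^-_\sigma\le\delta N+1$, the state at time
$\sigma$ is therefore ready.

Suppose instead that $n^-_\sigma>\delta N+1$. Then $n^+_\sigma\le\delta N+1$, so
$\sigma>2t_0$. Moreover $n^-\ge\delta N$ on $[t_0,\sigma]$. We repeat the
argument of the last paragraph for the mirror image of $F$, starting at time
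$t_0$ in place of $0$. It shows that this function is at most $N^2$ on
$[2t_0,\sigma]$. So the state at time $\sigma$ is the mirror image of a ready
state.
\end{proof}

\subsection{Filling the lattice}

\begin{lemma}\label{lem:step3}
There is a constant $C_3$ such that, from every ready state, the process is at
$\pp$ at time $C_3N$ with acceptable probability.
\end{lemma}

\begin{proof}
We work under $\PP''$, and put $t=C_3N$. No $-$'s are created, and they leave
from site $1$ at rate $\beta^*$. By Corollary \ref{cor:empty}, if $C_3$ is large,
they are all gone by time $t/2$ with probability $1-o(1)$. After that the lane
``not $+$'' consists of $0$'s. It receives no new particles, and it loses
particles at its exit at rate $\alpha$. By Corollary \ref{cor:empty} again, the
state at time $t$ is $\pp$ with probability $1-o(1)$.

It remains to bound the cost in \eqref{eq:girsanov}. We have
$B^-\le\delta N+1$. Also $n^+\ge\delta N$ at all times, and $F_0\le N^2$. By
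Remark \ref{rem:modified} we may use \eqref{eq:idle}, with $x=\delta N$. It gives
$T^R_0\le T^R_{\neq+}\le C\delta N$ with probability $1-o(1)$. So the density
$d\PP/d\PP''$ is acceptable on an event of $\PP''$-probability $1-o(1)$.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

Let $c_1$ be the constant of Proposition \ref{prop:stable}. We choose $\beta_0$
so small that all the preceding results apply, and so that the probability in
Proposition \ref{prop:reach} is at least $e^{-c_1N/8}$. Put
\[
R=e^{c_1N/4},\qquad\omega=e^{-c_1N/2}.
\]
By repeated use of Proposition \ref{prop:reach}, the probability of avoiding
$\{\pp,\mm\}$ during a time $R$ is at most $e^{-c_1N}$, for every initial state.
Together with Proposition \ref{prop:stable} and its mirror image, this gives the
following statement for large $N$.

\begin{lemma}\label{lem:regen}
From every initial state, with probability at least $1-\omega$, the process
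visits $\{\pp,\mm\}$ by time $R$, and it stays in the phase of the first of these
states that it visits for a further time $2R$.
\end{lemma}

\subsection{The proof of Theorem \ref{thm:main}}

We start the process from $\pi$. By Lemma \ref{lem:regen}, it lies in
$\Plus\cup\Minus$ at time $R$ with probability at least $1-\omega$. Its law at
that time is $\pi$. The sets $\Plus$ and $\Minus$ are disjoint, and they are
mirror images of each other. This proves (1).

For (2), put $t=N^2$. A single move cannot lead from $\Plus$ to $\Minus$, and the
total jump rate is at most $CN$. So the stationary process changes phase, or
visits the complement of $\Plus\cup\Minus$, during $[0,t]$ with probability at
most $CN^3\omega=o(1)$. Consequently the process started from
$\pi(\,\cdot\mid\Plus)$ stays in $\Plus$ during $[0,t]$ with probability
$1-o(1)$, and its law at each of these times is within $o(1)$ of
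$\pi(\,\cdot\mid\Plus)$ in total variation.

We apply \eqref{eq:idle} and \eqref{eq:zero} with $\delta=\delta_0$ and
$x=N^{3/2}$. Dividing by $t$ and taking expectations gives
\[
\pi(\tau_N\neq+\mid\Plus)\le C\beta+o(1),\qquad
\alpha\,\pi(\tau_N=0\mid\Plus)\le\theta_0\beta+o(1).
\]
Since $\theta_0<\theta+\eps$, this proves (2) for small $\beta$. \qed

\subsection{The proof of Theorem \ref{thm:flip}}

Proposition \ref{prop:stable} shows that $H>2/\omega$ with probability $1-o(1)$.
So $t_N\ge1/\omega$ for large $N$.

For the upper bound, switch off the stray moves and both ordinary moves on site
$1$. We apply Corollary \ref{cor:empty}, first to the lane of $+$'s and then to
the lane ``not $-$''. It shows that from any state the modified process reaches
$\mm$ by time $C'_\beta N$ with probability $1-o(1)$. On a path of this length,
the density of the original process with respect to the modified one is at least
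$e^{-(\alpha+2\beta)C'_\beta N}$. Repeating such attempts gives
$t_N\le e^{C_\beta N}$. This proves (1).

For (2) we use the regeneration argument of the pathwise approach to
metastability \cite{CGOV}. Let $u(t)=\PP_\pp(H>t)$, with $u(t)=1$ for $t<0$. We
claim that
\begin{equation}\label{eq:flat}
u(t)-u(t+R)\le\omega\qquad\text{for all }t .
\end{equation}
For $t<R$ this follows from Proposition \ref{prop:stable}. For $t\ge R$, apply
Lemma \ref{lem:regen} from time $t-R$. On the event of that lemma, if $H>t$, then
the state visited is $\pp$, and the process remains in $\Plus$ until time $t+R$.
This proves \eqref{eq:flat}.

Now let $\sigma$ be the first visit to $\{\pp,\mm\}$ after time $t$. On
$\{H>t\}$, outside an event of probability $2\omega$, we have $\sigma\le t+R$ and
the state at time $\sigma$ is $\pp$. In that case the conditional probability of
$H>t+s$ lies between $u(s)$ and $u(s-R)$. By \eqref{eq:flat},
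\[
|u(t+s)-u(t)u(s)|\le C\omega\qquad\text{for all }s,t\ge0 .
\]
Define $\bar t$ by $u(\bar t)=1/e$. The last inequality implies that
$u(x\bar t)\to e^{-x}$ for rational $x>0$, and hence for all $x>0$ by
monotonicity. Furthermore $\bar t\ge R$. From every state, the probability of
avoiding $\mm$ for a time $R+\bar t$ is at most $\omega+1/e\le\frac12$. So
$H/\bar t$ is uniformly integrable, and $t_N/\bar t\to1$. This proves (2).

Finally, let $X_t$ record which of $\pp$ and $\mm$ was visited most recently at
time $t$. By the strong Markov property and mirror symmetry, the times between
successive changes of $X$ are independent copies of $H$. So by (2), the process
$(X_{xt_N})_{x>0}$ converges in finite-dimensional distributions to the two-state
chain that flips at rate $1$. We have $R=o(t_N)$. Applying Lemma \ref{lem:regen}
from time $xt_N-R$, we see that with probability $1-o(1)$ the state at time
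$xt_N$ lies in the phase of $X_{xt_N}$. This proves (3).

In particular, the probability of $\Plus$ at time $xt_N$ tends to
$\frac12(1+e^{-2x})$. Since $\pi(\Plus)\le\frac12$, the last assertion of the
theorem follows. \qed

\end{document}
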